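\documentclass{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Learning Invertible Ground States in Polynomial Time: Local repairs, Filtering, Parent Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A gapped ground state on a lattice is invertible if, together with some partner state, it is obtained from a product state by a quasi-local unitary. This covers the whole trivial phase. We show that in any dimension such a state can be learned from copies in quantum polynomial time, as a circuit of near-linear size and polylogarithmic depth. Earlier methods take quasi-polynomial time. When the Hamiltonian is known, logarithmically many copies and a classical computation suffice, and no adiabatic path is needed.
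\end{abstract}

\section{Introduction}

Shallow circuit states are those produced from $\ket{0\ldots0}$ by a bounded number of layers of local gates, on a lattice of $n$ sites in dimension $D$. They are the simplest model of the trivial phase of matter \cite{CGW}. They can be learned efficiently: given copies of such a state, one can find in polynomial time a circuit that prepares it. This was shown for $D=2$ by Huang et al.\ \cite{Huang}, and for all $D$ by Landau and Liu \cite{LL} and by Kim, Kim and Ranard \cite{KKR}. Hu et al.\ extended it to mixed states \cite{Hu}.

Gapped ground states in the trivial phase form a much larger class. They are the ground states of finite-range Hamiltonians that can be deformed into an on-site Hamiltonian without closing the gap. The unitary that produces them is only quasi-local \cite{HW,BMNS}, and correlations decay without ever vanishing. A circuit that approximates such a state globally must in general have depth $d$ at least of order $\log n$, already on a line \cite{Malz}. The algorithms of \cite{LL,KKR,Hu} take time exponential in $d^D$. For $D\ge2$, therefore, they learn the trivial phase in quasi-polynomial time only. The treatment of quasi-local unitaries is explicitly left for future work in \cite{KKR}, and the recent structure theory of \cite{KKR2} also leaves the approximate setting open.

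This paper closes the gap between quasi-polynomial and polynomial time. It does so for all invertible ground states, i.e.\ those which become trivial when stacked with a suitable partner.

From the perspective of learning theory, our main result (Theorem \ref{th:learn}) is the following. Given copies of an invertible gapped ground state of an unknown finite-range Hamiltonian, a quantum algorithm running in time polynomial in $n/\eps$ outputs a circuit that prepares the state with fidelity $1-\eps$. The circuit has $n\,\polylog(n/\eps)$ two-qubit gates and depth $\polylog(n/\eps)$. The degree of the polynomial is an absolute constant: it depends neither on the dimension nor on the gap. Polynomial time was known for $D=1$, through matrix product states \cite{Cramer}. In higher dimensions the number of copies was under control \cite{YW}, but not the running time.

From the perspective of quantum simulation, the question is how to prepare the ground state of a known Hamiltonian when no gapped path to it is known. On a line this takes polynomial time \cite{LVV}. In higher dimensions there are general cooling schemes \cite{DCL}, whose fast convergence is proved for particular models, such as weakly interacting ones \cite{Zhan}. We show (Theorem \ref{th:known}) that for every invertible ground state the circuit can be computed classically in polynomial time, from the Hamiltonian and from marginals of constant size known to \emph{constant} precision.

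The proofs combine three steps. We first find, by a search of constant size, a channel on each block of the lattice which forgets the interior of the block and nearly fixes the state. We then let the Hamiltonian correct these channels, so that they fix the state exactly. The correction is small, so applying the channels at random still forgets the input. Finally, when the Hamiltonian is unknown, we learn a substitute: any candidate which fails to perform the correction reveals a direction in which to improve it.

The paper is organized as follows. Sections \ref{sec:prelim} and \ref{sec:states} introduce the tools and the class of states. Section \ref{sec:repairs} constructs the block channels. Section \ref{sec:filtered} corrects them and settles the case of a known Hamiltonian. Section \ref{sec:learning} settles the general case. The compilation into gates uses standard techniques and is given in Appendix \ref{app:circuits}.

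\section{Lattices, locality, and filters}\label{sec:prelim}

\noindent{\em Lattices.} The lattice is a finite set $\Lambda\subset\mathbb{Z}^D$ of $n$ sites, with the $\ell^\infty$ distance. Each site carries $q$ qubits. For $Z\subseteq\Lambda$, we write $Z^{+k}$ for the set of sites of $\Lambda$ within distance $k$ of $Z$. A \emph{Pauli at $x$} is a product of Pauli matrices on the qubits of $x$. The norm $\|\cdot\|$ is the operator norm, and a contraction is an operator of norm at most $1$. Channels act on observables, as unital completely positive maps. Their duals act on states. The state to be learned is $\psi$, and $\av{X}$ means $\bra\psi X\ket\psi$.

Our algorithms know a fixed list of \emph{parameters} $(D,q,q',r_0,\gamma,f)$, introduced below. All constants, and the exponents hidden in $\polylog$, may depend on these and on nothing else. We write $\negl(k)$ for a function, depending only on the parameters, that decays faster than every inverse power of $k$. Such functions are called \emph{negligible}. They are stable under sums, square roots, tail sums and multiplication by polynomials.

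\medskip
\noindent{\em Localizing an operator.} Let $\E_ZX$ be the average of $PXP$ over all products $P$ of Paulis at sites outside $Z$. Registers that are not attached to any site are left alone. The map $\E_Z$ is unital, positive and contractive, and it projects onto the operators that act trivially on $\Lambda\setminus Z$. Hence
\begin{equation}\label{eq:best}
\|X-\E_ZX\|\le 2\|X-X'\|\quad\text{whenever $X'$ acts trivially on $\Lambda\setminus Z$.}
\end{equation}
Averaging over one site at a time gives
\begin{equation}\label{eq:tele}
\|X-\E_ZX\|\le\sum_{y\notin Z}\ \max_{P\text{ at }y}\|[P,X]\|.
\end{equation}
We measure the dependence of an observable on single sites by
$$\Lip(O)=\max_{x\in\Lambda}\ \max_{P\text{ at }x}\|[P,O]\|,$$
a variant of the quantum Lipschitz constant of \cite{DMTL}. By \eqref{eq:tele},
\begin{equation}\label{eq:lip}
\|O-\E_{\Lambda\setminus Z}O\|\le|Z|\,\Lip(O).
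\end{equation}

\noindent{\em Hamiltonians.} Let $P_1,\ldots,P_M$ be the Pauli strings whose support has diameter at most $r_0$, so that $M=O(n)$. For $\theta\in[-1,1]^M$, let $H_\theta=\sum_a\theta_aP_a$. When $\theta$ is clear we write $X(t)=e^{itH_\theta}Xe^{-itH_\theta}$. We use the Lieb--Robinson bound \cite{LR,NSY} in the following form. There are constants $C,v$ such that, for all $\theta$ and all $X$ supported in $Z$,
\begin{equation}\label{eq:LR}
\|X(t)-e^{itH'}Xe^{-itH'}\|\le C\,|Z|\,\|X\|\,e^{v|t|-k},
\end{equation}
where $H'$ is the sum of the terms of $H_\theta$ supported in $Z^{+k}$. By \eqref{eq:best}, twice this bound holds for $\|X(t)-\E_{Z^{+k}}X(t)\|$.

\medskip
\noindent{\em The filter.} Following \cite{BMNS}, we fix a probability density with fast decay and a compactly supported Fourier transform:
$$w(s)=c\prod_{j\ge1}\left(\frac{\sin(s/8j^2)}{s/8j^2}\right)^2,\qquad \hat w(\omega)=\int w(s)e^{i\omega s}\,ds,$$
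where $c$ normalizes $w$. Each factor with $16j^2\le|s|$ is at most $1/4$, so $w(s)\le c\,4^{-\lfloor\sqrt{|s|}/4\rfloor}$. The Fourier transform of the $j$-th factor is supported in $[-1/4j^2,1/4j^2]$, and $\sum_j1/4j^2<1/2$. Thus $\hat w$ is real, and
$$|\hat w|\le1,\qquad\hat w(0)=1,\qquad\hat w(\omega)=0\ \text{ for }|\omega|\ge1/2.$$
Let $m_1=\int|s|w(s)\,ds$. For Hermitian $X$ and $X'$, the formula $\hat w(X)=\int w(s)e^{isX}ds$ gives
\begin{equation}\label{eq:oplip}
\|\hat w(X)-\hat w(X')\|\le m_1\|X-X'\|.
\end{equation}
In particular $m_1\ge2$.

\section{Gapped ground states and invertibility}\label{sec:states}

\noindent{\em Quasi-local unitaries.} Let $f$ be a function that decays faster than every inverse power.

\begin{definition}[Quasi-local unitary]
A unitary $U$ is \emph{$f$-local} if, for every site $x$, every contraction $X$ supported at $x$ and every $k\ge0$, both $X'=UXU^\dagger$ and $X'=U^\dagger XU$ satisfy $\|X'-\E_{\{x\}^{+k}}X'\|\le f(k)$.
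\end{definition}

\begin{lemma}[Conjugates of local operators]\label{lem:conj}
Let $U$ be $f$-local. Let $X$ be a contraction acting on $Z$ and on an extra register, on which $U$ does not act. Then
$$\|UXU^\dagger-\E_{Z^{+k}}(UXU^\dagger)\|\le|Z|\,\negl(k),$$
and likewise with $U^\dagger$ in place of $U$.
\end{lemma}
\begin{proof}
Let $P$ be a Pauli at a site at distance $j>k$ from $Z$. Then $\|[P,UXU^\dagger]\|=\|[U^\dagger PU,X]\|\le2f(j-1)$. There are at most $|Z|(2j+1)^D$ such sites. Sum over $j$ and apply \eqref{eq:tele}.\qed
\end{proof}

\noindent{\em The class of states.} We fix $0<\gamma\le1$ and $q'\ge0$.

\begin{definition}[Invertible ground state]\label{def:inv}
A state $\psi$ on $\Lambda$ is an \emph{invertible ground state} if both of the following hold.
\begin{itemize}
\item[$\bullet$] It is the unique ground state of some $H_{\theta^*}$, with spectral gap at least $\gamma$.
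\item[$\bullet$] After adding $q'$ \emph{partner} qubits to each site, there are a state $\varphi$ of these qubits and an $f$-local unitary $U$ such that $U\ket{0\ldots0}=\psi\otimes\varphi$.
\end{itemize}
\end{definition}
No algorithm below is given $U$ or $\varphi$. We assume neither translation invariance nor frustration-freeness. Tori are covered too, since folding each coordinate does not increase distances and merges at most $2^D$ sites into one.

\medskip
\noindent\emph{Example: shallow circuits.} If $\psi=U\ket{0\ldots0}$ with $U$ of constant depth, take $q'=0$. The Hamiltonian is a multiple of $\sum_iU\ket1\!\bra1_iU^\dagger$, where $i$ runs over the qubits.

\medskip
\noindent\emph{Example: the trivial phase.} Consider a $C^1$ path of finite-range Hamiltonians whose terms and derivatives are uniformly bounded, with unique ground states and a uniform gap. By \cite{HW,BMNS}, the ground states at its two ends are related by an $f$-local unitary, with $f$ independent of $\Lambda$. So if the path starts from an on-site Hamiltonian, it ends at an invertible ground state with $q'=0$. Allowing $q'>0$ includes the nontrivial invertible phases, of which Kitaev's $E_8$ state is the expected example \cite{Kitaev,KKR}.

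\medskip
\noindent{\em The task.} Throughout, $0<\eps<1/2$.

\begin{definition}[Preparation circuit]
An \emph{$\eps$-circuit for $\psi$} is a circuit of $n\,\polylog(n/\eps)$ two-qubit gates and depth $\polylog(n/\eps)$, acting on the system and on ancillas all initialized to $\ket0$, whose output $\rho$ on the system satisfies $\bra\psi\rho\ket\psi\ge1-\eps$.
\end{definition}
As in \cite{LL,KKR}, the ancillas are discarded at the end.

\section{Local repairs}\label{sec:repairs}

\noindent{\em Blocks.} Let $r\ge3$ be an integer, to be fixed in Proposition \ref{prop:contract}, and let $\ell=r^{D+2}$. Every cube of side $\ell$ in $\mathbb{Z}^D$ that meets $\Lambda$ defines a \emph{block} $B$, namely its intersection with $\Lambda$. Different cubes count as different blocks. Each site lies in exactly $N=\ell^D$ blocks, and the number $m$ of blocks satisfies $n\le m\le nN$.

A site of $B$ is \emph{deep} if its distance to the complement of the cube exceeds $2r$. A given site is deep in $(\ell-4r)^D$ blocks. So it fails to be deep in at most $4Dr\ell^{D-1}$ of the blocks that contain it.

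Let $W$ be a workspace of $(q+3q')\ell^D$ qubits, not attached to any site. Let $\chi$ be the isometry that appends $W$ in the state $\ket{0\ldots0}$.

\begin{definition}[Repair]\label{def:repair}
A \emph{$\delta$-repair} of $B$ consists of a Hermitian contraction $F$ acting on $B$ and $W$, and a positive contraction $\Pi$ supported in $B^{+3r}$. Writing $V=e^{i\pi F}$, we require:
\begin{itemize}
\item[(a)] $\|F\chi\psi\|\le\delta$.
\item[(b)] $\|VPV^\dagger-\E_Y(VPV^\dagger)\|\le\delta$ for every $x\in B$ and every Pauli $P$ at $x$, where $Y=\emptyset$ if $x$ is deep and $Y=\{x\}^{+2r}$ otherwise.
\item[(c)] $\av\Pi\ge1-\delta$.
\item[(d)] $\|\Pi O\Pi\|\le\av O+\delta$ for every positive contraction $O$ supported in $B^{+r}$.
\end{itemize}
Its \emph{channel} is $R_B(O)=\chi^\dagger V^\dagger OV\chi$.
\end{definition}
By (a), the channel nearly fixes $\psi$. By (b), it sends the contents of the deep sites to the workspace, and does not spread the others far. The operator $\Pi$ is a test that $\psi$ is likely to pass, and that only states resembling $\psi$ near $B$ can pass.

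The channel is a version of the replacement process of \cite{LL}. To construct it we conjugate a swap by $U$, a device due to Arrighi, Nesme and Werner \cite{ANW} and first used for learning in \cite{Huang}. It spares us from having to truncate $U$ itself.

\begin{lemma}[Repairs exist]\label{lem:exist}
If $\psi$ is an invertible ground state, every block has a $\negl(r)$-repair.
\end{lemma}
\begin{proof}
For the time being we count the partner qubits as part of their sites. We write $\approx$ for equality up to $\negl(r)$ in norm. All the sets involved have size polynomial in $r$, so the errors given by Lemma \ref{lem:conj} with $k=r$ are negligible.

\noindent$[$Constructing $F]$ Let $C$ be the set of sites of $B$ at distance more than $r$ from the complement of the cube. Then $C^{+r}\subseteq B$, and $\{x\}^{+r}\subseteq C$ for every deep $x$. Take an extra register $C'$ that is a copy of $C$. Let $S$ swap $C$ with $C'$, and let
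$$K=USU^\dagger,\qquad F_0=(1-K)/2,\qquad F=\E_BF_0 .$$
The operator $K$ is a Hermitian involution, so $F_0$ is a projector and $e^{i\pi F_0}=K$. Moreover $K$ fixes $\Psi=\psi\otimes\varphi\otimes\ket{0\ldots0}_{C'}$. By Lemma \ref{lem:conj} and \eqref{eq:best} we have $F\approx F_0$. Hence $V\approx K$ and $F\Psi\approx0$.

Let $P$ be a Pauli on the system qubits of $x\in B$. Then $U^\dagger PU\approx X$ for a contraction $X$ supported in $\{x\}^{+r}$. The operator $SXS$ acts on $\{x\}^{+r}$ and $C'$, and on $C'$ alone if $x$ is deep. Conjugating by $U$, we see that
$$VPV^\dagger\approx KPK\approx U(SXS)U^\dagger$$
is within $\negl(r)$ of an operator acting only on $Y$ and $C'$.

Now let $W$ consist of $C'$, the partner qubits of $B$, and as many qubits again to purify their reduced state in $\varphi$. Pad it with idle qubits if necessary. Choose the basis of $W$ so that the resulting pure state is $\ket{0\ldots0}$. The states $\chi\psi$ and $\Psi$ have the same marginal on the support of $F$, which gives (a). The previous paragraph and \eqref{eq:best} give (b).

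\noindent$[$Constructing $\Pi]$ Let $p$ be the projector onto $\ket{0\ldots0}$ on $B^{+2r}$. Let
$$\Pi_0=UpU^\dagger,\qquad\Pi_1=\bra\varphi\Pi_0\ket\varphi,\qquad\Pi=\bra\varphi\,\E_{B^{+3r}}\Pi_0\,\ket\varphi .$$
The last two are positive contractions on the system. The operator $\Pi$ is supported in $B^{+3r}$, and $\Pi\approx\Pi_1$ by Lemma \ref{lem:conj}. Since $\Pi_0$ fixes $\psi\otimes\varphi$, we have $\av{\Pi_1}=1$, which gives (c).

Let $O$ be as in (d). Then $U^\dagger OU\approx X$ with $X$ supported in $B^{+2r}$. So $pXp=\lambda p$, where $\lambda=\bra{0\ldots0}X\ket{0\ldots0}\approx\av O$. Hence $\Pi_0O\Pi_0\approx\av O\,\Pi_0$. Finally $O^{1/2}\Pi_1=\bra\varphi O^{1/2}\Pi_0\ket\varphi$, so that $\|\Pi_1O\Pi_1\|\le\|\Pi_0O\Pi_0\|$. This gives (d).\qed
\end{proof}

\begin{lemma}[Repairs can be found]\label{lem:find}
There are a negligible function $\delta=\delta(r)>0$ and a function $\kappa=\kappa(r)>0$ with the following property. From a density matrix within $\kappa$, in trace norm, of the marginal of $\psi$ on $B^{+3r}$, one can compute a $\delta$-repair of $B$ in time independent of $n$.
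\end{lemma}
\begin{proof}
Let $\delta_0(r)>0$ be the bound of Lemma \ref{lem:exist}. Consider the least $\delta$ for which (a)--(d) hold. It is a continuous function of $F$, of $\Pi$ and of the marginal on $B^{+3r}$. These range over a compact set, of which there are finitely many up to translation. So the function is uniformly continuous. It can be evaluated to any fixed precision, using a finite net of operators $O$ for (d).

Take a fine enough finite net of pairs $(F,\Pi)$, and a small enough $\kappa$. Then some pair of the net has estimated value at most $2\delta_0$, and every such pair is a $3\delta_0$-repair. Search the net, and let $\delta=3\delta_0$.\qed
\end{proof}

From now on $\delta$ is this function, and a $\delta$-repair $(F_B,\Pi_B)$ has been chosen for each block. The choices are made independently, with no consistency between overlapping blocks.

\begin{lemma}[Influence of a site]\label{lem:infl}
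Let $P$ be a Pauli at $x\in B$, and let $Y$ be as in (b). Then
$$\|[P,R_B(O)]\|\le2\,(|Y|+\delta\ell^D)\,\Lip(O).$$
\end{lemma}
\begin{proof}
We have $[P,R_B(O)]=\chi^\dagger V^\dagger[VPV^\dagger,O]V\chi$. By (b), $VPV^\dagger$ is the sum of a contraction acting on $Y$ and $W$, and of an operator of norm at most $\delta$ acting on $B$ and $W$. An operator $X$ acting on $Z$ and $W$ commutes with $\E_{\Lambda\setminus Z}O$. So $\|[X,O]\|\le2\|X\|\,|Z|\,\Lip(O)$, by \eqref{eq:lip}.\qed
\end{proof}

\section{Filtered repairs and state preparation}\label{sec:filtered}

Each repair damages $\psi$ by about $\delta$. To make this damage inverse polynomial by enlarging $r$ would bring back the cost we want to avoid. Instead we keep $r$ constant and remove the damage with the help of a Hamiltonian.

\subsection{Filtering}

The starting point is an observation of Kitaev \cite[Appendix D]{Kitaev}: averaging an operator over time, with a suitable filter, makes a gapped ground state one of its eigenvectors. We apply it to the tests $\Pi_B$. Fix $\theta\in[-1,1]^M$, not necessarily equal to $\theta^*$. Let
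$$A_\theta=H_\theta-\av{H_\theta},\qquad\sigma_\theta=\|A_\theta\psi\|.$$
Since $\|e^{-itA_\theta}\psi-\psi\|\le|t|\sigma_\theta$, every contraction $X$ satisfies
\begin{align}
|\av{X(t)}-\av X|&\le2|t|\,\sigma_\theta,\label{eq:drift}\\
\Big\|\int w(s)X(s/\gamma)\psi\,ds-\hat w(A_\theta/\gamma)X\psi\Big\|&\le m_1\sigma_\theta/\gamma.\label{eq:filter}
\end{align}

\begin{definition}[Filtered repair]\label{def:filtered}
For a Hermitian contraction $Q$ on the system, let
$$\widehat Q=\chi Q\chi^\dagger+(1-\chi\chi^\dagger),\qquad F_Q=\widehat QF_B\widehat Q,\qquad T_B[Q](O)=\chi^\dagger e^{-i\pi F_Q}Oe^{i\pi F_Q}\chi.$$
The \emph{filtered repair} of $B$ is the channel $T_B=T_B[Q_B]$, where
$$\wt\Pi_B=\int w(s)\,\Pi_B(s/\gamma)\,ds,\qquad Q_B=\hat w(\wt\Pi_B).$$
\end{definition}
Note that $\wt\Pi_B$ is a positive contraction, that $Q_B$ and $\widehat Q$ are Hermitian contractions, and that $T_B[1]=R_B$. The factor $Q_B$ switches the repair off on the states that pass the filtered test.

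\begin{definition}[Adapted Hamiltonian]
We say that $\theta$ is \emph{$\eta$-adapted} if $\sigma_\theta\le\eta$ and, for every block $B$, the vector $\xi_B=(\wt\Pi_B-\av{\wt\Pi_B})\psi$ has norm at most $\eta$.
\end{definition}

\begin{lemma}[Filtered repairs fix the state]\label{lem:fix}
The true vector $\theta^*$ is $0$-adapted. If $r$ is large enough and $\theta$ is $\eta$-adapted with $\eta\le\delta$, then the dual of $T_B$ moves $\ket\psi\!\bra\psi$ by at most $8\pi\eta$ in trace norm.
\end{lemma}
\begin{proof}
For $\theta=\theta^*$ we have $\sigma_\theta=0$. Because of the gap, $\hat w(A_\theta/\gamma)=\ket\psi\!\bra\psi$. So \eqref{eq:filter} gives $\wt\Pi_B\psi=\av{\Pi_B}\psi$, and $\xi_B=0$.

Now let $\theta$ be $\eta$-adapted. By (c) and \eqref{eq:drift}, the number $p=\av{\wt\Pi_B}$ is at least $1-\delta-2m_1\delta/\gamma$. This is at least $3/4$ for large $r$. Since $\hat w$ vanishes on $[1/2,1]$, we have $|\hat w(\lambda)|\le4|\lambda-p|$ for all $\lambda\in[0,1]$. Hence $\|Q_B\psi\|\le4\|\xi_B\|\le4\eta$. As $\widehat Q_B\chi\psi=\chi Q_B\psi$, we get $\|F_{Q_B}\chi\psi\|\le4\eta$. So $e^{i\pi F_{Q_B}}$ moves the vector $\chi\psi$ by at most $4\pi\eta$.\qed
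\end{proof}

The operator $Q_B$ is far from the identity. The next lemma shows that it nevertheless barely changes the channel. The reason is that the states which it switches off are states on which $F_B$ was already almost zero. Norms of maps are those induced by the operator norm.

\begin{lemma}[The correction is small and quasi-local]\label{lem:small}
Suppose that $\sigma_\theta\le\delta$. Then $T_B-R_B$ is a finite sum $\sum_{k\ge4r}\Delta_{B,k}$, where $\Delta_{B,k}$ is a difference of two channels acting on $B^{+k}$, and $\|\Delta_{B,k}\|\le\negl(k)$ uniformly in $r$.
\end{lemma}
\begin{proof}
We drop the index $B$. For Hermitian contractions $Q'$ and $Q''$,
\begin{equation}\label{eq:Tlip}
\|T[Q']-T[Q'']\|\le2\pi\|F_{Q'}-F_{Q''}\|\le4\pi\|Q'-Q''\|.
\end{equation}

\noindent$[$Small$]$ We have $F_Q-F=(\widehat Q-1)F\widehat Q+F(\widehat Q-1)$ and $1-\widehat Q=\chi(1-Q)\chi^\dagger$. So $\|T-R\|\le4\pi\|F\chi(1-Q)\|$. Next, $1-e^{is\wt\Pi}$ equals $\wt\Pi$ times an operator of norm at most $|s|$. Therefore
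\begin{equation}\label{eq:small}
\|F\chi(1-Q)\|\le m_1\|F\chi\wt\Pi\|\le m_1\int w(s)\,\|F\chi\,\Pi(s/\gamma)\|\,ds .
\end{equation}
Let $G=\chi^\dagger F^2\chi$. It is a positive contraction supported in $B$, and $\av G\le\delta^2$ by (a). We have
$$\|F\chi\,\Pi(t)\|^2=\|\Pi(t)\,G\,\Pi(t)\|=\|\Pi\,G(-t)\,\Pi\|.$$
Let $|t|\le\sqrt r$. By \eqref{eq:LR}, $G(-t)$ is within $\negl(r)$ of the positive contraction $\E_{B^{+r}}G(-t)$. By (d) and \eqref{eq:drift},
$$\|\Pi\,G(-t)\,\Pi\|\le\av{G(-t)}+\delta+\negl(r)\le\delta^2+2\sqrt r\,\delta+\delta+\negl(r).$$
This is negligible. The range $|s|>\gamma\sqrt r$ in \eqref{eq:small} has negligible weight, and the norm in the integrand is at most $1$. Hence $\|T-R\|\le\negl(r)$.

\noindent$[$Quasi-local$]$ For $k\ge4r$ let $Q^{(k)}=\hat w(\E_{B^{+k}}\wt\Pi)$, which is supported in $B^{+k}$. The support of $\Pi$ lies in $B^{+3r}$, whose size is bounded by a polynomial in $k$, and $k-3r\ge k/4$. Split the integral defining $\wt\Pi$ at $|s|=\sqrt k$, and use \eqref{eq:LR} for the inner part. This gives $\|\wt\Pi-\E_{B^{+k}}\wt\Pi\|\le\negl(k)$. By \eqref{eq:oplip} and \eqref{eq:Tlip}, we get $\|T-T[Q^{(k)}]\|\le\negl(k)$.

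It remains to set $\Delta_{4r}=T[Q^{(4r)}]-R$, and $\Delta_k=T[Q^{(k)}]-T[Q^{(k-1)}]$ for $k>4r$. These vanish for large $k$, since $\Lambda$ is finite.\qed
\end{proof}

\subsection{Convergence}

We now repair a block chosen at random, i.e.\ we apply $T=\frac1m\sum_BT_B$. The following is a bulk-against-boundary argument in the manner of Dobrushin and Shlosman \cite{DS}. Quantum versions of Dobrushin's method have been used at high temperature \cite{MZ,RFA,BLMT}.

\begin{proposition}[Contraction]\label{prop:contract}
For all $r$ larger than a constant, and all $\theta$ with $\sigma_\theta\le\delta$, every observable $O$ satisfies
$$\Lip(T(O))\le\Big(1-\frac1{2n}\Big)\Lip(O).$$
\end{proposition}
\begin{proof}
Fix a Pauli $P$ at $x$, and write $\partial=[P,\cdot\,]$. We may assume $\Lip(O)\le1$. If $x\notin B$ then $\partial$ commutes with $R_B$. Therefore
\begin{align*}
m\,\partial T(O)={}&\sum_{B\not\ni x}T_B(\partial O)+\sum_{B\ni x}\partial R_B(O)\\
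&+\sum_{B\not\ni x}\sum_k(\partial\Delta_{B,k}-\Delta_{B,k}\partial)(O)+\sum_{B\ni x}\sum_k\partial\Delta_{B,k}(O).
\end{align*}
Channels are contractive, so the first sum has norm at most $m-N$.

By Lemma \ref{lem:infl}, the second sum has norm at most
$$8Dr\ell^{D-1}(4r+1)^D+2\delta\ell^{2D}.$$
Since $\ell=r^{D+2}$, this is $O(N/r)$.

In the last two sums, only the pairs with $x\in B^{+k}$ contribute, because otherwise $\partial$ commutes with $\Delta_{B,k}$. For each $k$ there are at most $(\ell+2k)^D$ such blocks. A difference of two channels acting on $Z=B^{+k}$ annihilates $\E_{\Lambda\setminus Z}O$. So \eqref{eq:lip} gives
$$\|\partial\Delta_{B,k}(O)\|\le2(\ell+2k)^D\|\Delta_{B,k}\|,\qquad\text{while}\qquad\|\Delta_{B,k}(\partial O)\|\le\|\Delta_{B,k}\|.$$
By Lemma \ref{lem:small}, these two sums contribute at most
$$3\sum_{k\ge4r}(\ell+2k)^{2D}\,\negl(k)=\negl(r).$$

For large $r$ the total is thus at most $m-N/2$. We conclude using $m\le nN$.\qed
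\end{proof}

We now fix $r$ so that Lemma \ref{lem:fix} and Proposition \ref{prop:contract} apply. Then $r$, $\ell$, $\delta$ and $\kappa$ are constants.

The channels $T_B$ are never written down as matrices. They are described by short circuits, which simulate $H_\theta$ near $B$. The next lemma is proved in Appendix \ref{app:circuits}, where block-encodings are recalled.

\begin{lemma}[Circuits for filtered repairs]\label{lem:circ}
Given $\theta$, the repair of $B$ and $0<\zeta<1/2$, one can compute classically, in time polynomial in $1/\zeta$:
\begin{itemize}
\item[$\bullet$] a block-encoding of $\wt\Pi_B$ with normalization $1$ and error $\zeta$;
\item[$\bullet$] a circuit implementing the dual of $T_B$ up to $\zeta$ in diamond norm.
\end{itemize}
Each has $\polylog(1/\zeta)$ two-qubit gates, acting on fresh ancillas and on $B^{+L}$, where $L=\polylog(1/\zeta)$.
\end{lemma}

\begin{proposition}[Preparation]\label{prop:prep}
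Let $t=\lceil2n\ln(64n/\eps^2)\rceil$ and $\eta=\min(\delta,\eps^2/(128\pi t))$. Given the repairs and an $\eta$-adapted $\theta$, a randomized classical algorithm outputs an $\eps$-circuit for $\psi$ with probability at least $1-\eps/2$, in time polynomial in $n/\eps$.
\end{proposition}
\begin{proof}
Draw $t$ blocks uniformly and independently. Starting from $\ket{0\ldots0}$, apply their circuits from Lemma \ref{lem:circ} in turn, with $\zeta=\eps^2/(16t)$. The number of gates is $n\,\polylog(n/\eps)$.

\noindent$[$Fidelity$]$ Let $O_t=T^t(\ket\psi\!\bra\psi)$. By Proposition \ref{prop:contract}, $\Lip(O_t)\le2e^{-t/2n}$. By \eqref{eq:lip} with $Z=\Lambda$, the operator $O_t$ is within $2ne^{-t/2n}$ of a scalar. By Lemma \ref{lem:fix}, $\av{O_t}\ge1-8\pi\eta t$. Hence
$$\bra{0\ldots0}O_t\ket{0\ldots0}\ge1-8\pi\eta t-4ne^{-t/2n}\ge1-\eps^2/8.$$
Up to $t\zeta=\eps^2/16$, the left-hand side is the expected fidelity of the output. The expected infidelity is thus less than $\eps^2/4$. By Markov's inequality, the infidelity exceeds $\eps$ with probability at most $\eps/4$.

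\noindent$[$Depth$]$ Say that two blocks conflict if their $L$-neighbourhoods meet. A block conflicts with at most $\Gamma=\polylog(n/\eps)$ blocks. Call chain a subsequence of the draws in which consecutive terms conflict. A chain of length $h$ exists with probability at most
$$\binom th\Big(\frac\Gamma m\Big)^{h-1}\le m\Big(\frac{e\,t\,\Gamma}{hm}\Big)^h .$$
This is at most $\eps/4$ for $h=\lceil2et\Gamma/m+\log_2(4m/\eps)\rceil$, which is $\polylog(n/\eps)$ because $m\ge n$. If there is no such chain, the $t$ circuits can be arranged in $h$ parallel rounds.\qed
\end{proof}

\begin{theorem}[Preparation without a path]\label{th:known}
For every choice of the parameters there are constants $R$, $\kappa>0$ and a randomized classical algorithm with the following property. Let $\psi$ be an invertible ground state of $H_{\theta^*}$. The algorithm is given $\theta^*$, $\eps$, and the marginals of $\psi$ on all balls of radius $R$, up to $\kappa$ in trace norm. It runs in time polynomial in $n/\eps$, and outputs an $\eps$-circuit for $\psi$ with probability at least $1-\eps/2$.

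Such marginals can be obtained, with probability at least $1-\eps/4$, by single-qubit measurements on $O(\log(n/\eps))$ copies of $\psi$.
\end{theorem}
\begin{proof}
Let $R=\ell+3r$, and compute the repairs by Lemma \ref{lem:find}. By Lemma \ref{lem:fix}, Proposition \ref{prop:prep} applies to $\theta=\theta^*$.

For the last claim, measure every qubit of every copy in a random Pauli basis, as in \cite{HKP}. There are $O(n)$ Pauli strings supported in balls of radius $R$. Each copy measures a given one with constant probability, and each is needed to constant precision only. Hoeffding's inequality and a union bound conclude.\qed
\end{proof}

In \cite{LL,KKR} the marginals must be known to inverse polynomial precision. For the states considered here, they must also be known on regions that grow with $n$. In Theorem \ref{th:known} all the precision is supplied by the Hamiltonian. As in \cite{KKR}, copies are not needed at all if the Hamiltonian has locally indistinguishable ground states, in the sense that its restrictions to patches of constant size determine the marginals up to $\kappa$.

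Some such information is necessary, unless $\mathrm{NP}\subseteq\mathrm{BQP}$. Indeed, a Boolean circuit with a unique satisfying input can be laid out on a grid, as a classical Hamiltonian with a constant gap. Its unique ground state is a product state that reveals the input, and finding this input is NP-hard under randomized reductions \cite{VV}.

\section{Learning from copies}\label{sec:learning}

It remains to find an adapted $\theta$ when $\theta^*$ is unknown. We cannot hope to recover $\theta^*$, since many Hamiltonians may share the ground state $\psi$. Nor is it clear that being adapted is a convex condition. However, each of the two ways of failing to be adapted yields a hyperplane that separates $\theta$ from $\theta^*$, and that can be measured on copies of $\psi$. The first comes from the correlation matrix of Qi and Ranard \cite{QR}. The second comes from $\xi_B$. If this vector is not small, then it is an excitation whose energy is low for $H_\theta$, whereas every excitation has energy at least $\gamma$ for $H_{\theta^*}$.

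\begin{lemma}[Separation]\label{lem:sep}
Let $\theta\in[-1,1]^M$.
\begin{itemize}
\item[(i)] Let $g_a=-\sum_b\theta_b\big(\mathrm{Re}\av{P_aP_b}-\av{P_a}\av{P_b}\big)$. Then $|g_a|\le2M$, and
$$g\cdot(\theta^*-\theta)=\sigma_\theta^2.$$
\item[(ii)] For a block $B$, let $g_a=\bra{\xi_B}P_a\ket{\xi_B}-\|\xi_B\|^2\av{P_a}$. Then $|g_a|\le2$, and
$$g\cdot(\theta^*-\theta)\ge\frac\gamma2\|\xi_B\|^2-\frac{5m_1M}{\gamma}\,\sigma_\theta .$$
\end{itemize}
\end{lemma}
\begin{proof}
$[$(i)$]$ We have $g\cdot\theta'=-\mathrm{Re}\av{A_{\theta'}A_\theta}$ for every $\theta'$, and $A_{\theta^*}\psi=0$.

\noindent$[$(ii)$]$ Write $\xi=\xi_B$, and note that $\|\xi\|\le1$. We have $g\cdot\theta'=\bra\xi A_{\theta'}\ket\xi$ for every $\theta'$. Since $\xi$ is orthogonal to $\psi$, the gap gives $g\cdot\theta^*\ge\gamma\|\xi\|^2$.

Apply \eqref{eq:filter} to the contraction $X=\Pi_B-\av{\wt\Pi_B}$. It shows that $\xi$ is within $m_1\sigma_\theta/\gamma$ of $\xi_0=\hat w(A_\theta/\gamma)X\psi$. The vector $\xi_0$ has norm at most $1$, and lies in the spectral subspace where $|A_\theta|\le\gamma/2$. So $\bra{\xi_0}(A_\theta-\gamma/2)\ket{\xi_0}\le0$. Since $\|A_\theta-\gamma/2\|\le5M/2$, it follows that
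$$g\cdot\theta-\frac\gamma2\|\xi\|^2=\bra\xi(A_\theta-\gamma/2)\ket\xi\le5M\,\frac{m_1\sigma_\theta}{\gamma}.$$
Subtracting the two bounds gives the claim.\qed
\end{proof}

\begin{proposition}[Learning an adapted Hamiltonian]\label{prop:adapt}
Given the repairs, $0<\eta<1$ and copies of $\psi$, a quantum algorithm outputs an $\eta$-adapted $\theta$ with probability at least $1-\eps/4$. It takes time polynomial in $n$, $1/\eta$ and $\log(1/\eps)$.
\end{proposition}
\begin{proof}
We run a perceptron. Let
$$\sigma_0=\frac{\gamma^2\eta^2}{40m_1M},\qquad\mu=\frac{\sigma_0^2}2,\qquad\lambda=\frac\mu{18M^3}.$$
Note that $\sigma_0\le\eta$ and $\mu\le\gamma\eta^2/8$. Start from $\theta=0$, and repeat the following round.
\begin{enumerate}
\item Estimate $\sigma_\theta^2$ up to $\sigma_0^2/4$. If the estimate is at least $3\sigma_0^2/4$, let $g$ be as in Lemma \ref{lem:sep}(i) and go to Step 3.
\item Estimate every $\|\xi_B\|^2$ up to $\eta^2/4$. If one of the estimates is at least $3\eta^2/4$, let $g$ be as in Lemma \ref{lem:sep}(ii) for that block. Otherwise stop and output $\theta$.
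\item Compute an estimate $g'$ of $g$, up to $\mu/4M$ in each coordinate. Replace $\theta$ by the point of $[-1,1]^M$ closest to $\theta+\lambda g'$.
\end{enumerate}

\noindent$[$Correctness$]$ Assume that all estimates are accurate. Step 2 is only reached when $\sigma_\theta\le\sigma_0$. So if the algorithm stops, then $\theta$ is $\eta$-adapted.

\noindent$[$Termination$]$ Whenever Step 3 is reached, we have $g\cdot(\theta^*-\theta)\ge\mu$. Coming from Step 1, this is because $\sigma_\theta^2\ge\mu$. Coming from Step 2, it is because
$$\frac\gamma2\cdot\frac{\eta^2}2-\frac{5m_1M\sigma_0}\gamma=\frac{\gamma\eta^2}8\ge\mu .$$
Hence $g'\cdot(\theta^*-\theta)\ge\mu/2$, while $\|g'\|_2^2\le9M^3$. Projecting onto the cube does not increase the distance to $\theta^*$. So each update decreases $\|\theta-\theta^*\|_2^2$ by at least
$$\lambda\mu-9M^3\lambda^2=\frac{\mu^2}{36M^3}.$$
This quantity is initially at most $M$. There are therefore at most $36M^4/\mu^2$ updates.

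\noindent$[$Estimation$]$ Each estimated quantity is a polynomial of bounded degree, with polynomially many bounded coefficients, in numbers of the form $\mathrm{Re}\av X$. Here $X$ is a product of at most three operators among the $P_a$ and the $\wt\Pi_B$. For instance, with $p=\av{\wt\Pi_B}$,
$$\bra{\xi_B}P_a\ket{\xi_B}=\av{\wt\Pi_BP_a\wt\Pi_B}-2p\,\mathrm{Re}\av{P_a\wt\Pi_B}+p^2\av{P_a}.$$
Lemma \ref{lem:circ} provides a block-encoding of each such $X$. The Hadamard test, run on fresh copies of $\psi$, then estimates $\mathrm{Re}\av X$ to inverse polynomial precision in polynomial time. Hoeffding's inequality and a union bound over all rounds give the success probability.\qed
\end{proof}

The vector $\theta$ found in this way need not be close to $\theta^*$, and $\psi$ need not be the ground state of $H_\theta$. Being adapted is all that Section \ref{sec:filtered} requires. We can now state our main result.

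\begin{theorem}[Invertible implies learnable]\label{th:learn}
For every choice of the parameters there is a quantum algorithm with the following property. Given $\Lambda$, $\eps$ and copies of an unknown invertible ground state $\psi$ on $\Lambda$, it outputs an $\eps$-circuit for $\psi$ with probability at least $1-\eps$. Its running time and its number of copies are at most $C\,(n/\eps)^{c_0}$, where $C$ depends on the parameters and $c_0$ is an absolute constant.
\end{theorem}
\begin{proof}
Estimate the marginals as in Theorem \ref{th:known}, and compute the repairs by Lemma \ref{lem:find}. Let $\eta$ be as in Proposition \ref{prop:prep}, and find an $\eta$-adapted $\theta$ by Proposition \ref{prop:adapt}. Then apply Proposition \ref{prop:prep}. The three failure probabilities add up to at most $\eps$. In every running time, the parameters enter only through constant and polylogarithmic factors.\qed
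\end{proof}

The algorithms of \cite{LL,KKR} need only local measurements and a classical computer, whereas Proposition \ref{prop:adapt} runs quantum circuits on the copies. They also apply, in quasi-polynomial time, to all states of polylogarithmic depth. That larger class contains pseudorandom states under standard cryptographic assumptions \cite{SHH}, so it is not expected to be learnable in polynomial time. Theorem \ref{th:learn} shows that the gapped ground states of the trivial phase escape this barrier.

\section{Conclusion}

{\em Summary of results.} We have studied gapped ground states of finite-range Hamiltonians in invertible phases, in any dimension. Their constant-size marginals, known to constant precision, determine channels that repair them approximately. Filtering with a parent Hamiltonian makes these repairs exact, at the price of a small quasi-local correction, and random repairs then converge to the state. A Hamiltonian suitable for this purpose can be learned from copies. As a consequence these states can be learned in polynomial time, and prepared in polylogarithmic depth without any knowledge of an adiabatic path.

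{\em Future work.} We have not optimized the exponent $c_0$, and the constant $C$, which comes from an exhaustive search, is very large. It would be interesting to know whether the quantum computation in Proposition \ref{prop:adapt} can be replaced by local measurements. Our results do not cover topologically ordered phases, whose exactly solvable representatives are learned in \cite{KKR}. There an isolated anyon cannot be removed within a block, so that Definition \ref{def:repair} has to be replaced. Nor do they cover expander graphs, on which the boundary of a block is as large as its bulk.

\appendix

\section{Circuits}\label{app:circuits}

This appendix proves Lemma \ref{lem:circ}.

\subsection{Block-encodings}

A \emph{block-encoding} of $X$, with normalization $\alpha$ and error $\zeta$, is a unitary circuit $\mathcal U$ with ancillas such that
$$\|\alpha\bra{0\ldots0}\,\mathcal U\ket{0\ldots0}-X\|\le\zeta,$$
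where the bra and the ket refer to the ancillas. We use the following facts from \cite{GSLW}. All the circuits involved can be computed in classical polynomial time.
\begin{itemize}
\item[$\bullet$] Block-encodings of contractions with normalization $1$ can be multiplied, and their errors add up.
\item[$\bullet$] From block-encodings of $X_1,\ldots,X_J$ with normalization $1$, one obtains a block-encoding of $\sum_jc_jX_j$ with normalization $\sum_j|c_j|$. It uses one controlled call to each, and a number of further gates polynomial in $J$.
\item[$\bullet$] From a block-encoding of a Hermitian $X$ with normalization $\alpha$ and error $\zeta/2|s|$, one obtains a block-encoding of $e^{isX}$ with normalization $1$ and error $\zeta$. It uses $O(\alpha|s|+\log(1/\zeta))$ calls to it and to its inverse, possibly controlled, and a number of further gates per call that is linear in the number of ancillas.
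\end{itemize}
A block-encoding of a unitary with normalization $1$ and error $\zeta$ implements this unitary up to $O(\sqrt\zeta)$ in diamond norm, once the ancillas are discarded.

\subsection{Proof of Lemma \ref{lem:circ}}

Let $\zeta'=\zeta^3$. It suffices to treat $\zeta$ smaller than a constant.

\medskip
\noindent{\em Localizing.} Choose $S=O(\log^2(1/\zeta'))$ such that the weight of $w$ outside $[-S,S]$ is at most $\zeta'$. By \eqref{eq:LR} there is $L=O(S)$ with the following property: replacing $H_\theta$ by the sum $H'$ of its terms supported in $B^{+L}$ changes $\wt\Pi_B$ by $O(\zeta')$. The operator $H'/\gamma$ is a linear combination of Pauli strings. So it has a block-encoding whose size and normalization $\alpha$ are $\polylog(1/\zeta)$.

\medskip
\noindent{\em Discretizing.} Let $\tau=1/(\alpha+1)$. Since $\hat w$ vanishes outside $[-1/2,1/2]$, the Poisson summation formula gives, for $|\omega|\le2\alpha$,
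$$\sum_{j\in\mathbb Z}\tau\,w(j\tau)\,e^{i\omega j\tau}=\sum_{k\in\mathbb Z}\hat w(\omega+2\pi k/\tau)=\hat w(\omega).$$
In particular the weights $\tau w(j\tau)$ add up to $1$. Working in an eigenbasis of $H'$, we get
$$\int w(s)\,e^{isH'/\gamma}\,\Pi_B\,e^{-isH'/\gamma}\,ds=\sum_{j\in\mathbb Z}\tau\,w(j\tau)\,e^{ij\tau H'/\gamma}\,\Pi_B\,e^{-ij\tau H'/\gamma}.$$
In the same way, $\hat w(X)=\sum_jw(j)e^{ijX}$ for every Hermitian contraction $X$. By the decay of $w$, each of these two sums can be truncated to $\polylog(1/\zeta)$ terms and renormalized, with error $O(\zeta')$. The weights can be computed to the required precision in time polynomial in $1/\zeta$, by truncating the product that defines $w$.

\medskip
\noindent{\em Assembling.} The operators $\Pi_B$ and $F_B$ are contractions on a constant number of qubits, so they have block-encodings of constant size. The first sum yields a block-encoding of $\wt\Pi_B$. The second sum then yields one of $Q_B$. Controlling it on $W$ being in the state $\ket{0\ldots0}$ gives one of $\widehat Q_B$. Multiplying gives one of $F_{Q_B}$, and a last Hamiltonian simulation gives one of $e^{i\pi F_{Q_B}}$.

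There are a bounded number of stages. Each multiplies the size and the error by at most $\polylog(1/\zeta)$. The final error in diamond norm is therefore at most $\sqrt{\zeta'}\,\polylog(1/\zeta)\le\zeta$. Discarding $W$ and the ancillas gives the dual of $T_B$.\qed

\end{document}
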